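\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\A}{\mathbf A}
\newcommand{\C}{\mathbf C}
\newcommand{\N}{\mathbf N}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\ii}{\mathbf i}
\newcommand{\varep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[The factors of the Brown--Thompson groups]{Isomorphism of the von Neumann algebras of the Brown--Thompson groups}
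\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the II$_1$ factors generated by the regular representations of Richard Thompson's group $F$ and of its $n$-ary versions $F_n$.
We prove that they are all isomorphic.
This follows from a general statement: allowing new rational breakpoints changes neither the factor of $F_n$ nor that of Thompson's group $T$.
The isomorphisms are limits of flows obtained by repeating a single operator at every point of a rational orbit.
\end{abstract}

\maketitle

\section*{Introduction}

Richard Thompson's groups $F$ and $T$ consist of the dyadic piecewise linear homeomorphisms of the interval and of the circle \cite{CFP}.
Replacing binary trees by $n$-ary ones gives the Brown--Thompson groups $F_n$, with $F_2=F$ \cite{Brown}.
They are pairwise non-isomorphic, since the abelianisation of $F_n$ is $\Z^n$.
Much of what is known about the unitary representations of these groups comes from Jones' technology, in which one local operator is repeated at every vertex of a tree \cite{Jones,BJ}.
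For the Pythagorean representations built in this way, Brothier and Wijesena isolated an atomic part and decomposed it \cite{BW}.
In their description the rational points of the interval, and the characters of the groups of germs at these points, play the leading role.

This article concerns the regular representation and the II$_1$ factor $L(G)$ that it generates.
Jolissaint proved that $L(F)$ is a McDuff factor, and Picioroaga did the same for $L(F_n)$ \cite{Jolissaint,Picioroaga}.
Further structural results on factors of Thompson-like groups can be found in \cite{BZ,Bashwinger,SDK,JW}.
The most basic classification question is whether $L(F_n)$ depends on $n$.
Had $F$ been amenable, Connes' theorem would have made all of these factors hyperfinite \cite{Connes}.
It is now known that $F$ is not amenable \cite{OpenAI-F,KL}, so none of them is.

{\bf Brief outline of the article.}
We show that $L(F_n)$ does not depend on $n$.
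The group $F_{n+1}$ can be obtained from $F_n$ by enlarging the groups of germs along one rational orbit from $\Z$ to $\Z^2$.
We prove that such an enlargement never changes the group factor.

{\bf Detailed content of the article and main results.}
Our main result is the following.

\begin{letterthm}\label{theo:A}
For all $n,m\geq 2$ the II$_1$ factors $L(F_n)$ and $L(F_m)$ are isomorphic.
\end{letterthm}

Fix $n\geq2$ and consider the affine group
$$\A:=\{x\mapsto n^ex+d:\ e\in\Z,\ d\in(n-1)\Z[1/n]\}.$$
A set $S$ is {\it admissible} if it is $\A$-invariant and $\Z[1/n]\subset S\subset\Q$.
Let $F_n[S]$ be the group of homeomorphisms of $[0,1]$ that are made of finitely many pieces of elements of $\A$ and have their breakpoints in $S$.
When $n=2$ define $T[S]$ in the same way on the circle $\R/\Z$.
The smallest choice $S=\Z[1/n]$ gives $F_n$ and $T$.

\begin{letterthm}\label{theo:B}
Let $S$ be an admissible set. The following assertions hold.
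\begin{enumerate}
\item The factors $L(F_n)$ and $L(F_n[S])$ are isomorphic.
\item When $n=2$, the factors $L(T)$ and $L(T[S])$ are isomorphic.
\end{enumerate}
In both cases the inclusion of the first factor in the second is a pointwise $\|\cdot\|_2$-limit of isomorphisms.
\end{letterthm}

Theorem \ref{theo:A} is the case where one adds the orbit of $1/(n+1)$.
Note that $T$ is simple, whereas $T[S]$ maps onto $\Z$ as soon as $S\neq\Z[1/2]$: add up the jumps of $\log_2g'$ along a non-dyadic orbit.
An easier version of our argument removes the germs at the two ends of the interval, and shows that $L(F)$ is also the factor of a simple group.

\begin{letterthm}\label{theo:C}
The factors $L([F,F])$ and $L(F)$ are isomorphic.
\end{letterthm}

Here is the idea behind Theorem \ref{theo:B}.
We add one orbit at a time, so that the larger group is generated by the smaller one and an element $s$ with a single new breakpoint.
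It suffices to find automorphisms of the larger factor that almost fix the smaller group and carry $s$ close to the smaller factor.
A Rokhlin-type argument gives a unitary $e^{\ii H}$, supported near the breakpoint, that conjugates $s$ close to the smaller factor.
This conjugation does not almost fix the smaller group, which moves the breakpoint.
We therefore place a copy of $H$ at {\it every} point of the orbit.
The sum of the copies diverges, but each group element permutes all but finitely many of them, so the sum defines a derivation and hence a flow.
The main difficulty is that the orbit is dense, so the copies overlap and disturb one another.
We overcome this by switching off the harmful copies with a slowly varying weight.

{\bf Plan of the article.}
Section \ref{sec:prelim} collects facts on piecewise linear maps, flows and limits of isomorphisms.
In Section \ref{sec:flows} we attach derivations to a rational orbit and estimate them.
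In Section \ref{sec:iso} we choose the operator $H$ and prove the three theorems.

{\bf Comparison to earlier work.}
The exponentiation of polynomial trace-preserving derivations (Lemma \ref{lem:flow}) is the argument that Voiculescu used for semicircular systems \cite{Voiculescu}.
The strategy of combining such flows with a limiting argument is suggested by the recent isomorphism of the free group factors \cite{OpenAI-free}, see also \cite{Shlyakhtenko}.
The limiting argument itself (Lemma \ref{lem:limit}) is of a classical kind going back to McDuff \cite{McDuff}.
That Thompson's groups preserve the standard intervals up to finitely many exceptions is the basis of Farley's proof of the Haagerup property \cite{Farley}.
The projections of Subsection \ref{sec:rokhlin} are standard; Jiang and Wu, following Bruce and Geffen, use them at the endpoints of the interval to study central sequences of $L(F)$ \cite{JW,BG}.

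The groups $F_n[S]$ and $T[S]$ are finite germ extensions in the sense of Belk, Hyde and Matucci \cite{BHM}, and groups of the form $F[S]$ appear in the work of Golan \cite{Golan}.
The identification of one of them with $F_{n+1}$ is a computation with the diagram groups of Guba and Sapir \cite{GS97,GS06}, similar to the identification of Jones' subgroup with $F_3$ \cite{GolanSapir}, and we claim no novelty for it.
The new ingredients are the flows of Section \ref{sec:flows} and their use in Section \ref{sec:iso}.
The proofs do not use the non-amenability of $F$.

\section{Preliminaries}\label{sec:prelim}

{\bf Convention.}
Groups are countable and discrete.
A group $G$ is viewed inside $\C[G]\subset L(G)$.
The canonical trace is $\tau$, we put $\|x\|_2=\tau(x^*x)^{1/2}$, and $\dist$ refers to this norm.
Embeddings and isomorphisms of von Neumann algebras are unital and trace-preserving.
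We write $\ii=\sqrt{-1}$ and
$$q:=n-1.$$

\subsection{Piecewise linear maps}
A {\it standard interval} is an interval $[j/n^l,(j+1)/n^l)$ with $j\in\Z$ and $l\geq0$.
Two standard intervals are nested or disjoint.
A {\it PL map} is a map made of finitely many pieces of elements of $\A$.
We regard elements of $T[S]$ as right-continuous bijections of $[0,1)$ and count their discontinuities among their breakpoints.

The usual definition of $F_n$ only asks for slopes in $n^\Z$ and breakpoints in $\Z[1/n]$.
The pieces then belong to $\A$, because the intercept is $0$ on the first piece and changes by an element of $q\Z[1/n]$ at each breakpoint.
Note also that $f(x)\equiv x$ modulo $q\Z[1/n]$ for all $f\in\A$ and $x\in\Z[1/n]$.
The following fact is classical \cite{BS}.

\begin{lemma}\label{lem:interpolation}
Let $a<b$ and $c<d$ be in $\Z[1/n]$, with $a\equiv c$ and $b\equiv d$ modulo $q\Z[1/n]$.
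There is a PL homeomorphism $[a,b]\to[c,d]$ with breakpoints in $\Z[1/n]$.
Consequently, $F_n$ acts transitively on the intersection of $(0,1)$ with any $\A$-orbit.
\end{lemma}

\begin{proof}
Cut both intervals into standard ones.
Each piece has length congruent to $1$ modulo $q\Z[1/n]$, so the two numbers of pieces agree modulo $q$.
Subdividing a piece adds $q$ to this number, so we may make them equal and match the pieces affinely.
For the last assertion, restrict an element of $\A$ to a small interval with endpoints in $\Z[1/n]$ around the given point, and extend it on both sides.
\end{proof}

\subsection{Derivations and flows}
We use three elementary facts.
First, $\|e^{\ii K}-e^{\ii K'}\|_2\leq\|K-K'\|_2$ for self-adjoint $K,K'$.
Second, if two groups of homeomorphisms have disjoint supports, then their von Neumann algebras commute and $\|xy\|_2=\|x\|_2\|y\|_2$ for $x$ in the first and $y$ in the second.
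We say that they are {\it independent}.
Third, if $\delta$ is a derivation of $\C[G]$ and $x$ is a Laurent polynomial in $g_1,\dots,g_r\in G$, then the Leibniz rule gives
\begin{equation}\label{eq:leibniz}
\|\delta(x)\|_2\leq c\max_i\|\delta(g_i)\|_2,
\end{equation}
where $c$ depends only on the polynomial.

\begin{definition}
A derivation $\delta:\C[G]\to\C[G]$ is {\it tracial} if $\delta(x^*)=\delta(x)^*$ and $\tau(\delta(x))=0$ for all $x$.
\end{definition}

\begin{lemma}\label{lem:flow}
Let $G$ be finitely generated and let $\delta$ be a tracial derivation of $\C[G]$.
There is an automorphism $\theta$ of $L(G)$ with the following property.
If $g\in G$, $K=K^*\in\C[G]$ and $\delta':=\delta-\ii[K,\cdot\,]$, then
$$\|\theta(g)-e^{\ii K}ge^{-\ii K}\|_2\leq\|\delta'(K)\|_2+\|\delta'(g)\|_2.$$
In particular, $\|\theta(g)-g\|_2\leq\|\delta(g)\|_2$.
\end{lemma}

\begin{proof}
Fix a finite symmetric generating set, with word length $|\cdot|$.
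Choose $c\geq1$ so that the image under $\delta$ of each generator has $\ell^1$-norm at most $c$ and is supported in the ball of radius $c$.
The Leibniz rule gives
$$\|\delta^j(g)\|_{\ell^1}\leq c^j\prod_{i=0}^{j-1}(|g|+ic).$$
Hence $\theta_u(x):=\sum_ju^j\delta^j(x)/j!$ converges in $\ell^1(G)$ for all $x\in\C[G]$ and all real $u$ with $|u|<c^{-2}$.
The map $\theta_u$ is a trace-preserving $*$-homomorphism, so it extends to an embedding of $L(G)$ in itself.

The operator $-\ii\delta$ is symmetric on $\ell^2(G)$ and $\C[G]$ consists of analytic vectors.
By Nelson's theorem it is essentially self-adjoint \cite{Nelson}.
The unitary group that it generates agrees with $\theta_u$ for small $u$.
Thus $\theta_u$ has dense range and is an automorphism, and the $\theta_u$ extend to a one-parameter group with $\frac{d}{du}\theta_u(x)=\theta_u(\delta(x))$ for $x\in\C[G]$.

Put $\theta:=\theta_1$.
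Since $\delta(K)=\delta'(K)$ we have $\|\theta_u(K)-K\|_2\leq u\|\delta'(K)\|_2$ for $u\geq0$.
The derivative of $e^{-\ii uK}\theta_u(g)e^{\ii uK}$ is unitarily conjugate to
$$\ii[\theta_u(K)-K,\theta_u(g)]+\theta_u(\delta'(g)),$$
so its $2$-norm is at most $2u\|\delta'(K)\|_2+\|\delta'(g)\|_2$.
Integrate over $[0,1]$.
\end{proof}

\subsection{Limits of isomorphisms}

\begin{definition}
An inclusion of groups $G_0\subset G$ is {\it invisible} if the inclusion $L(G_0)\subset L(G)$ is a pointwise $\|\cdot\|_2$-limit of isomorphisms from $L(G_0)$ onto $L(G)$.
\end{definition}

\begin{lemma}\label{lem:limit}
The following assertions hold.
\begin{enumerate}
\item Let $G$ be generated by a subgroup $G_0$ and elements $s_1,\dots,s_r$.
Assume that there are automorphisms $\theta^\nu$ of $L(G)$, $\nu\in\N$, such that $\|\theta^\nu(g)-g\|_2\to0$ for all $g$ in a generating set of $G_0$, and $\dist(\theta^\nu(s_i),L(G_0))\to0$ for all $i$.
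Then $G_0\subset G$ is invisible.
\item If all the inclusions of a chain $G_0\subset G_1\subset\cdots$ are invisible, then so is $G_0\subset G:=\bigcup_jG_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $M:=L(G_0)$ and $N:=L(G)$.
Take $\|\cdot\|_2$-dense sequences $(x_i)_{i\geq1}$ and $(z_i)_{i\geq1}$ in their unit balls.
Fix $\varep>0$ and a finite subset $Y_0$ of the unit ball of $M$, and let $\Psi_0:M\to N$ be the inclusion.
We construct embeddings $\Psi_j:M\to N$ and increasing finite subsets $Y_j\ni x_1,\dots,x_j$ of the unit ball of $M$ such that
\begin{itemize}
\item $\|\Psi_{j+1}(x)-\Psi_j(x)\|_2\leq2^{-j}\varep$ for $x\in Y_j$;
\item $\dist(z_i,\Psi_j(Y_j))\to0$ as $j\to\infty$, for each $i$.
\end{itemize}
The $\Psi_j$ then converge pointwise to an embedding with dense range, that is, to an isomorphism.
It is within $2\varep$ of the inclusion on $Y_0$.

Proof of (1).
The set of $z\in N$ with $\dist(\theta^\nu(z),M)\to0$ is a $\|\cdot\|_2$-closed $*$-subalgebra, as one sees using the conditional expectation $E_M$.
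So it is all of $N$.
Likewise $\theta^\nu(x)\to x$ for all $x\in M$.
We take each $\Psi_j$ to be an automorphism of $N$, restricted to $M$.
Given $\Psi_j$ and $Y_j$, choose $\theta=\theta^\nu$ that moves each element of $Y_j$ by at most $2^{-j}\varep$ and sends $\Psi_j^{-1}(z_i)$ within $2^{-j}$ of $M$ for all $i\leq j$.
Set $\Psi_{j+1}:=\Psi_j\circ\theta^{-1}$.
Form $Y_{j+1}$ by adding to $Y_j$ the element $x_{j+1}$ and the $E_M(\theta(\Psi_j^{-1}(z_i)))$ with $i\leq j$.

Proof of (2).
We take each $\Psi_j$ to be an isomorphism onto $M_j:=L(G_j)$, and include in $Y_j$ the elements $\Psi_j^{-1}(E_{M_j}(z_i))$ with $i\leq j$.
Then $\Psi_{j+1}$ is $\Psi_j$ followed by an isomorphism $M_j\to M_{j+1}$ that is close enough to the inclusion on $\Psi_j(Y_j)$.
\end{proof}

\subsection{Rokhlin projections}\label{sec:rokhlin}
Let $z_0,\dots,z_L$ be a basis of a free abelian group.
In its von Neumann algebra they are independent random variables, uniformly distributed on the circle.
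Compare them by their arguments in $[0,2\pi)$, and define the following projections for $0\leq i<L$:
\begin{itemize}
\item $E_i$ is the event that $z_i$ is the smallest of $z_0,\dots,z_{L-1}$;
\item $E_i'$ is the event that $z_{i+1}$ is the smallest of $z_1,\dots,z_L$;
\item $P$ is the event that the smallest of $z_0,\dots,z_L$ is neither $z_0$ nor $z_L$.
\end{itemize}
The $E_i$ form a partition of unity into projections of trace $1/L$, and the shift $z_j\mapsto z_{j+1}$ sends $E_i$ to $E_i'$.
With the convention $E_L:=0$ we have
\begin{equation}\label{eq:rokhlin}
PE_i'=PE_{i+1},\qquad PE_0=0,\qquad\tau(1-P)\leq2/L.
\end{equation}

\section{Derivations Associated to a Rational Orbit}\label{sec:flows}

In this section $S$ is an admissible set made of finitely many $\A$-orbits, and $\Omega\subset\Q$ is an $\A$-orbit disjoint from $S$.
The pair $G_0\subset G$ is either $F_n[S]\subset F_n[S\cup\Omega]$ or, when $n=2$, $T[S]\subset T[S\cup\Omega]$.
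Congruences are modulo $q\Z$.

\subsection{Charts along the orbit}
For a rational number $x$ the sequence $(n^lx)_{l\geq0}$ is eventually periodic modulo $q\Z$.
So we can fix $p\in\Omega$ and a minimal $m\geq1$ with $n^mp\equiv p$.
Call a number {\it cyclic} if it is congruent to $n^lp$ for some $l\geq0$.

Let $\A^+\subset\A$ be the monoid of maps $x\mapsto n^{-l}(x+d)$ with $l\geq0$ and $d\in q\Z$.
It sends standard intervals to standard intervals, and it contains
$$\kappa(x):=p+n^{-m}(x-p).$$
The map $\kappa$ generates the stabiliser of $p$ in $\A$.
Indeed, if $(n^e-1)p\in q\Z[1/n]$ with $e>0$, then multiplying by a large power of $n^m$ gives $n^ep\equiv p$, so $m$ divides $e$.

Let $I$ be the standard interval of length one containing $p$, and put
$$J:=\kappa(I)\subset I.$$
The point $p$ is interior to $J$, since $p\notin\Z[1/n]$.
It is the only cyclic point of $J$.
Indeed, if $b\in J$ is cyclic, then $\kappa^{-1}(b)\equiv n^mb\equiv b$; as both $\kappa^{-1}(b)$ and $b$ lie in $I$ they are equal, so $b=p$.

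For $a\in\Omega$ the set $\Lambda(a):=\{l\geq0:\ n^la\equiv p\}$ is non-empty.
It is an arithmetic progression of difference $m$, and we write $\ell(a)$ for its first term.
The {\it chart} at $a$ is the element of $\A^+$ given by
$$\varphi_a(x):=a+n^{-\ell(a)}(x-p).$$

\begin{lemma}\label{lem:charts}
The following assertions hold.
\begin{enumerate}
\item Let $f\in\A$. Then $\varphi_{f(a)}^{-1}f\varphi_a$ is a power of $\kappa$ for all $a\in\Omega$. It is the identity for all but finitely many $a$ in any bounded set.
\item If $\chi\in\A^+$ and $b\in\Omega\cap J$ is different from $p$, then $\varphi_{\chi(b)}=\chi\varphi_b$.
\item Let $x\in\Q$. If $k$ is large enough, then $x$ lies in the closure of $\varphi_a\kappa^k(J)$ for no $a\in\Omega\setminus\{x\}$.
\item Each $x\in\Omega$ lies in $\varphi_a(J)$ for only finitely many $a\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that a bounded set contains only finitely many $a\in\Omega$ with $\ell(a)$ below a given bound.

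Proof of (1).
The map fixes $p$, so it is a power of $\kappa$.
Write $f(x)=n^ex+d$ and choose $l_0\geq|e|$ with $n^{l_0}d\in q\Z$.
For $l\geq l_0$ we have $l\in\Lambda(f(a))$ if and only if $l+e\in\Lambda(a)$.
Suppose that $\ell(a)-e\geq l_0+m$.
Then the progression $\Lambda(f(a))$ misses $[l_0,l_0+m)$, hence also $[0,l_0)$, and so $\ell(f(a))=\ell(a)-e$.
Thus $f\varphi_a$ and $\varphi_{f(a)}$ have the same slope, and they agree at $p$.

Proof of (2).
Let $n^{-l}$ be the slope of $\chi$, so that $n^l\chi(b)\equiv b$.
Since $b$ is not cyclic, $\Lambda(\chi(b))$ has no element below $l$.
Hence $\ell(\chi(b))=l+\ell(b)$.

Proof of (3) and (4).
If $x=\varphi_a(y)$, then $y\equiv n^{\ell(a)}x$, and $y=p$ exactly when $a=x$.
The set $\{n^lx:\ l\geq0\}+q\Z$ is closed and discrete, while the intervals $\kappa^k(J)$ shrink to $p$.
This gives (3).
If $x\in\Omega$, $y\in J$ and $\ell(a)\geq\ell(x)$, then $y$ is cyclic, so $a=x$.
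This gives (4).
\end{proof}

\subsection{The local group and the new generator}
Let $\Gamma$ be the group of PL homeomorphisms of $\R$ that are the identity outside $J$ and have their breakpoints in $\Z[1/n]\cup\Omega$.
For a bijection $\chi$ we write $\chi_*g:=\chi g\chi^{-1}$ when $g$ is a map, and $\chi_*f:=f\circ\chi^{-1}$ when $f$ is a numerical function.
If $\chi\in\A$, then $\chi_*$ defines an embedding $L(\Gamma)\to L(\Gamma)$ when $\chi(J)\subset J$, and an embedding $L(\Gamma)\to L(G)$ when $\chi(J)\subset[0,1)$.

\begin{notation}
Write $J=[c^-,c^+)$, $J^-:=[c^-,\kappa(c^-))$ and $J^+:=[\kappa(c^+),c^+)$.
The intervals $\kappa^i(J^\pm)$, $i\geq0$, partition $J\setminus\{p\}$.
Using Lemma \ref{lem:interpolation} we fix:
\begin{itemize}
\item an element $t\in\Gamma$ that equals $\kappa$ on $[\kappa(c^-),p]$, is the identity to the right of $p$, and has all its breakpoints other than $p$ in $\Z[1/n]$;
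\item non-trivial elements $y^\pm\in\Gamma$ supported in $J^\pm$, with breakpoints in $\Z[1/n]$.
\end{itemize}
Put $t_i:=\kappa^i_*t$ and $y_i^\pm:=\kappa^i_*y^\pm$ for $i\geq0$.
Finally, put
$$O:=\Omega\cap[0,1),\qquad O_J:=(\Omega\cap J)\setminus\{p\},$$
fix a point $o\in O$, and let $s:=(\varphi_o)_*t\in G$.
\end{notation}

\begin{lemma}\label{lem:generation}
The group $G$ is generated by $G_0$ and $s$. Both $G_0$ and $G$ are finitely generated.
\end{lemma}

\begin{proof}
Suppose that $g\in G$ has a breakpoint $a\in O$.
The two pieces of $g$ at $a$ differ by an element of the stabiliser of $a$ in $\A$.
By Lemma \ref{lem:interpolation}, some $F_n$-conjugate $s'$ of $s$ fixes $a$ and has $a$ as its only breakpoint in $O$.
Its left piece at $a$ generates this stabiliser and its right piece is the identity.
So for a suitable $j\in\Z$ the element $g(s')^j$ has fewer breakpoints in $O$ than $g$.
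This proves the first assertion.
The second follows by induction on the number of orbits, since $F_n$ and $T$ are finitely generated \cite{Brown,CFP}.
\end{proof}

{\bf Test maps.}
Fix a finite generating set $\Sigma$ of $G_0$.
The {\it test maps} are the elements of $\Sigma$ together with $t,y^-,y^+$.
Put $O_g:=O$ for $g\in\Sigma$, and $O_g:=O_J$ for the other three.
A test map $g$ permutes $O_g$ and has no breakpoint in it.
By Lemma \ref{lem:charts}(1) there are integers $j(g,a)$, $a\in O_g$, such that
$$g\varphi_a=\varphi_{ga}\kappa^{j(g,a)}\quad\text{near }p,$$
and the set $X(g):=\{a\in O_g:\ j(g,a)\neq0\}$ is finite.
Note that $X(y^\pm)\subset J^\pm$.
We fix once and for all a constant $C\geq1$ with
$$\sum_{a\in O_g}|j(g,a)|\leq C\quad\text{for all test maps }g.$$

{\bf Windows.}
Given an integer $k$, the {\it window} of $a\in\Omega$ is the standard interval $J_a:=\varphi_a\kappa^k(J)$, which contains $a$.
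We call $k$ {\it large} if $k\geq C$ and if, whenever $x$ is $o$ or a breakpoint of a test map, $x$ lies in the closure of no window $J_a$ with $a\neq x$.
By Lemma \ref{lem:charts}(3) all sufficiently big integers are large.
Assume that $k$ is large.
Then a test map $g$ is affine on $J_a$ for every $a\in O_g$.
Moreover $J_a\subset[0,1)$ for $a\in O$, and $J_a\subset J\setminus\{p\}$ for $a\in O_J$.

Let $\xi$ be either an element of $L(\Gamma)$ or a finitely supported function on $O_J$, extended by zero.
In the second case $\|\cdot\|_2$ is the $\ell^2$-norm.
Define the {\it copy} of $\xi$ at $a$ and the {\it defect} of $\xi$ by
$$\xi_a:=(\varphi_a\kappa^k)_*\xi,\qquad\df(\xi):=\|\kappa_*\xi-\xi\|_2.$$
For a test map $g$ and $a\in O_g$ we have $g_*\xi_a=(\varphi_{ga}\kappa^{k+j(g,a)})_*\xi$.
Therefore
\begin{equation}\label{eq:defect}
g_*\xi_a=\xi_{ga}\ \text{ if }a\in O_g\setminus X(g),\qquad\sum_{a\in X(g)}\|g_*\xi_a-\xi_{ga}\|_2\leq C\df(\xi).
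\end{equation}

\subsection{Construction of the derivations}

\begin{construction}\label{con:derivation}
We start from the following data:
\begin{itemize}
\item an integer $L\geq1$ and a large integer $k$;
\item a self-adjoint $H\in\C[\Gamma]$ such that, for every group element in the support of $H$, the set of its breakpoints in $\Omega$ is exactly $\{p\}$;
\item a function $\omega:O_J\to[0,1]$ with finite support contained in $J^-\cup J^+$, equal to $1$ on $X(y^-)\cup X(y^+)$.
\end{itemize}
Let $\psi:\Z\to[0,1]$ increase linearly from $0$ to $1$ on $[0,k]$, equal $1$ on $[k,k+L]$, decrease linearly to $0$ on $[k+L,2k+L]$, and vanish elsewhere.
Put
$$\beta:=\sum_{i\geq0}\psi(i)\,\kappa^i_*\omega,\qquad B:=\sum_{a\in O}\beta_a,\qquad\alpha:=\max(0,1-B).$$
By Lemma \ref{lem:charts}(4) the sum defining $B$ is finite at each point of $O$.
The {\it weight} $\alpha:O\to[0,1]$ says how strongly each copy of $H$ is switched on.
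With $K_a:=\alpha(a)H_a$ we define
\begin{equation}\label{eq:delta}
\delta(g):=\ii\sum_{a\in O}\left(K_{ga}\,g-g\,K_a\right)\quad\text{for }g\in G,
\end{equation}
and we put $\delta':=\delta-\ii[H_o,\cdot\,]$.
\end{construction}

Since the functions $\kappa^i_*\omega$ have disjoint supports, the defect of $\beta$ is
$$\zeta:=\df(\beta)=\sqrt{2/k}\,\|\omega\|_2.$$
We also put
$$\sigma:=\max_\pm\|\omega\circ y^\pm-\omega\|_2,\qquad\eta:=\zeta\|H\|_2+\df(H).$$
The purpose of the weight is the last item below, in which $\df(H)$ does not appear.

\begin{proposition}\label{prop:estimates}
The sums \eqref{eq:delta} are finite and define a tracial derivation of $\C[G]$. Moreover, the following assertions hold.
\begin{enumerate}
\item $\|\delta(g)\|_2\leq C\eta$ for all $g\in\Sigma$.
\item $\|\delta'(s)\|_2\leq(C+1)\eta$.
\item If $i\geq2k+L$, then $\delta'((t_i)_o)$ belongs to $(\kappa^i_*\C[\Gamma])_o$ and $\|\delta'((t_i)_o)\|_2\leq C\eta$.
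\item If $k\leq i\leq k+L$, then $\|\delta'((y_i^\pm)_o)\|_2\leq(\sigma+C\zeta)\|H\|_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
A group element in the support of $H_a$ has $a$ as its unique breakpoint in $\Omega$.
So the $H_a$ have pairwise disjoint supports, and in particular they are orthogonal.

\textbf{Claim 1.}
Let $g$ be a test map and let $\gamma:O_g\to[0,1]$ be such that $\gamma\circ g-\gamma$ is finitely supported.
Then the sum
$$\Delta(g,\gamma):=\sum_{a\in O_g}\left(\gamma(ga)H_{ga}-\gamma(a)\,g_*H_a\right)$$
has finitely many non-zero terms, and
$$\|\Delta(g,\gamma)\|_2\leq\|\gamma\circ g-\gamma\|_2\,\|H\|_2+C\df(H).$$
The last term can be omitted when $\gamma$ vanishes on $X(g)$.

Indeed, the term of index $a$ equals
$$(\gamma(ga)-\gamma(a))H_{ga}+\gamma(a)(H_{ga}-g_*H_a).$$
Apply orthogonality to the first summands and \eqref{eq:defect} to the second.

Put $B_J:=\sum_{b\in O_J}\beta_b$, a function on $O_J$.
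Applying \eqref{eq:defect} to $\beta$ shows that the following differences are finitely supported and satisfy
\begin{equation}\label{eq:B}
\|B\circ g-B\|_2\leq C\zeta\ \ (g\in\Sigma),\qquad\|B_J\circ g-B_J\|_2\leq C\zeta\ \ (g=t,y^\pm).
\end{equation}
For $g\in\Sigma$ we have $\delta(g)=\ii\Delta(g,\alpha)g$.
The function $x\mapsto\max(0,1-x)$ is $1$-Lipschitz, so Claim 1 shows that this sum is finite and gives (1).

\textbf{Claim 2.}
Let $l\geq0$, $\chi:=\varphi_o\kappa^l$ and $g\in\{t,y^-,y^+\}$. Then
$$\alpha\circ\chi=\max(0,\,1-B_J-\beta\circ\kappa^{l-k})\ \text{ on }O_J,$$
and, term by term,
$$\delta'(\chi_*g)=\ii\,\chi_*\big(\Delta(g,\alpha\circ\chi)\,g\big).$$

Take $a\in O\setminus\{o\}$.
The standard interval $J_a$ does not contain the point $o$ of the standard interval $\chi(J)$.
So either $J_a$ is disjoint from $\chi(J)$, or it is contained in it.
In the first case $\beta_a$ vanishes on $\chi(J)$, while $\chi_*g$ fixes $a$ and commutes with $H_a$.
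The second case occurs exactly when $a=\chi(b)$ with $b\in O_J$.
Then $\varphi_a=\chi\varphi_b$ by Lemma \ref{lem:charts}(2), so $\beta_a=\chi_*\beta_b$ and $H_a=\chi_*H_b$.

It remains to consider $a=o$.
We have $\beta_o\circ\chi=\beta\circ\kappa^{l-k}$, which gives the first formula.
Since $\beta(p)=0$ and $o$ lies in no other window, we have $\alpha(o)=1$.
As $\chi_*g$ fixes $o$, the term of index $o$ in $\delta(\chi_*g)$ is $\ii[H_o,\chi_*g]$.
This gives the second formula.

We now combine the two claims with \eqref{eq:B}.

Proof of (2).
Take $l=0$ and $g=t$.
The function $\beta\circ\kappa^{-k}$ is supported in $\kappa^k(J)$.
There $t$ acts as $\kappa$ to the left of $p$ and trivially to the right of $p$.
So composing with $t$ changes this function by at most $\zeta$ in $\ell^2$-norm, and changes $\alpha\circ\chi$ by at most $(C+1)\zeta$.

Proof of (3).
Take $l=k+i$ and $g=t$, so that $\chi_*g=(t_i)_o$.
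The function $\beta\circ\kappa^i$ vanishes on $J$, because $\psi$ vanishes on $[2k+L,\infty)$.
So composing with $t$ changes $\alpha\circ\chi$ by at most $C\zeta$.

Proof of (4).
Take $l=k+i$ and $g=y^\pm$.
The map $g$ is the identity outside $J^\pm$, and $\beta\circ\kappa^i=\omega$ on $J^\pm$.
So composing with $g$ changes $\alpha\circ\chi$ by at most $\sigma+C\zeta$.
Moreover $\alpha\circ\chi$ vanishes on $X(g)$, because $\omega=1$ there.

\textbf{Claim 3.}
Formula \eqref{eq:delta} defines a tracial derivation.

The elements $g\in G$ with $K_{ga}=gK_ag^{-1}$ for all but finitely many $a$ form a subgroup.
We have seen that it contains $\Sigma$ and $s$, so it is $G$ by Lemma \ref{lem:generation}.
Summing the identity
$$K_{gha}\,gh-gh\,K_a=(K_{gha}\,g-g\,K_{ha})h+g(K_{ha}\,h-h\,K_a)$$
over $a$ gives the Leibniz rule.
Taking adjoints in \eqref{eq:delta} and reindexing gives $\delta(g)^*=\delta(g^{-1})$.
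Finally $\tau(K_ag)\neq0$ for at most one $a$, since the supports of the $K_a$ are disjoint.
Hence
$$\tau(\delta(g))=\ii\sum_a\tau(K_{ga}g)-\ii\sum_a\tau(K_ag)=0.\qedhere$$
\end{proof}

\section{Isomorphisms of Group Factors}\label{sec:iso}

\subsection{An operator that removes a breakpoint}
We keep the notation of Section \ref{sec:flows}.
The operator $H$ reads a position $i$ to the left of $p$ and a position $j$ to the right of $p$.
It then applies, much closer to $p$, a one-sided shift whose length is $j-i$ modulo an integer $\mu$.
The two-sided shift $\kappa$ preserves $j-i$, so it almost fixes $H$.
The one-sided shift $t$ lowers $j-i$ by one, and this cancels its breakpoint.

\begin{construction}\label{con:H}
We make the following choices in order.
\begin{enumerate}
\item An integer $\mu\geq2$. Let $r(i,j)\in\{0,\dots,\mu-1\}$ be the residue of $j-i$ modulo $\mu$.
\item A self-adjoint Laurent polynomial $h$ in $t$, with no constant term, such that $\|e^{\ii h}-t\|_2\leq\mu^{-2}$.
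A partial sum of the Fourier series of the principal argument will do.
Put $h_i:=\kappa^i_*h$ and $D:=\mu\|h\|$.
\item A positive multiple $L$ of $\mu$.
Apply Subsection \ref{sec:rokhlin} to each half of a basis $z_0^-,\dots,z_L^-,z_0^+,\dots,z_L^+$ of a free abelian group, obtaining projections $E_i^\pm$ and $P^\pm$.
\item Self-adjoint Laurent polynomials $Z_{ij}$ in this basis, for $0\leq i,j<L$, with
$$\sum_{i,j}\|Z_{ij}-E_i^-E_j^+\|_2\leq L^{-1/2}.$$
\end{enumerate}
Given a large integer $k$, substitute $z_i^\pm:=y^\pm_{k+i}$.
This is legitimate since these elements have infinite order and disjoint supports.
Put $R:=2k+L$ and
$$H:=\sum_{0\leq i,j<L}r(i,j)\,Z_{ij}\,h_{R+i}\in\C[\Gamma].$$
\end{construction}

The $z_i^\pm$ are supported outside $\kappa^R(J)$, so they are independent of $\kappa^R_*L(\Gamma)$.
In particular $H$ is self-adjoint.
Each element of its support is a non-zero power of some $t_l$ multiplied by a word in the $z_i^\pm$.
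So $H$ is allowed in Construction \ref{con:derivation}.
The following bounds do not depend on $k$.

\begin{lemma}\label{lem:H}
We have $\|H\|_2\leq2D$ and $\df(H)\leq6DL^{-1/2}$. Moreover,
$$\dist\left(e^{\ii H_o}\,s\,e^{-\ii H_o},\,L(G_0)\right)\leq\frac{2D}{\sqrt L}+\frac2\mu+\sqrt{\frac2L+\frac1\mu}.$$
\end{lemma}

\begin{proof}
Consider the self-adjoint operator and the unitary
$$\widehat H:=\sum_{i,j}r(i,j)\,E_i^-E_j^+\,h_{R+i},\qquad U:=\sum_{i,j}E_i^-E_j^+\,t_{R+i}^{\,r(i,j)}.$$
We have $\|\widehat H\|\leq D$ and $\|H-\widehat H\|_2\leq DL^{-1/2}$, so $\|H\|_2\leq2D$.
By \eqref{eq:rokhlin} and the equality $r(i+1,j+1)=r(i,j)$ we have $P^-P^+\kappa_*\widehat H=P^-P^+\widehat H$.
Since $\tau(1-P^-P^+)\leq4/L$ we get $\df(\widehat H)\leq4DL^{-1/2}$, and so $\df(H)\leq6DL^{-1/2}$.

By independence,
$$\|e^{\ii\widehat H}-U\|_2\leq\max_{0\leq r<\mu}\|e^{\ii rh}-t^r\|_2\leq1/\mu.$$
Thus $\|e^{\ii H}-U\|_2\leq DL^{-1/2}+1/\mu$.
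It remains to show that $U_osU_o^*$ is within $(2/L+1/\mu)^{1/2}$ of $L(G_0)$.

Read in the chart $\varphi_o\kappa^k$, the map $s$ acts on $J$ as $\kappa$ to the left of $p$ and trivially to the right of $p$.
Hence $sU_os^{-1}=V_o$, where
$$V:=\sum_{i,j}\kappa_*(E_i^-)E_j^+\,t_{R+i+1}^{\,r(i,j)}.$$
So $U_osU_o^*=(UV^*)_o\,s$, and \eqref{eq:rokhlin} gives
$$P^-UV^*=\sum_{i,j}P^-E_{i+1}^-E_j^+\,t_{R+i+1}^{\,r(i+1,j)-r(i,j)}.$$
The exponent is $-1$ unless $\mu$ divides $j-i$.
Let $Q$ be the sum of the projections $P^-E_{i+1}^-E_j^+$ over the pairs for which $\mu$ does not divide $j-i$.
Then $\tau(Q)=\tau(P^-)(1-1/\mu)$.

For every $l$ the element $(t_l^{-1})_o\,s$ is the identity near $o$ and has its breakpoints in $\Z[1/n]$, so it belongs to $G_0$.
So do the $(z_i^\pm)_o$.
Therefore $Q_oU_osU_o^*\in L(G_0)$.
Its distance to the unitary $U_osU_o^*$ is $\tau(1-Q)^{1/2}\leq(2/L+1/\mu)^{1/2}$.
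\end{proof}

\subsection{Adding rational breakpoints}

\begin{theorem}\label{theo:one-orbit}
The inclusion $G_0\subset G$ of Section \ref{sec:flows} is invisible.
\end{theorem}

\begin{proof}
We apply Construction \ref{con:derivation} to the operator $H$ of Construction \ref{con:H}, with the same $L$ and $k$.
By Lemma \ref{lem:H},
\begin{equation}\label{eq:eta}
\eta\leq2D\zeta+6DL^{-1/2}.
\end{equation}

\textbf{Claim 1.}
There are a constant $c_1$ depending only on $\mu$ and $h$, and a constant $c_2$ depending only on $\mu,h,L$ and the polynomials $Z_{ij}$, such that
$$\|\delta'(H_o)\|_2\leq c_1\eta+c_2(\sigma+C\zeta).$$

Put $d_i:=\delta'((h_{R+i})_o)$. By the Leibniz rule,
$$\delta'(H_o)=\sum_{i,j}r(i,j)\,(Z_{ij})_o\,d_i+\sum_{i,j}r(i,j)\,\delta'((Z_{ij})_o)\,(h_{R+i})_o.$$
The second sum is bounded by $c_2(\sigma+C\zeta)$, by \eqref{eq:leibniz}, Proposition \ref{prop:estimates}(4) and the bound $\|H\|_2\leq2D$.

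Consider the first sum.
By \eqref{eq:leibniz} and Proposition \ref{prop:estimates}(3) we have $\|d_i\|_2\leq cC\eta$, where $c$ depends only on $h$.
Moreover $d_i$ lies in $(\kappa^R_*\C[\Gamma])_o$, so it is independent of the $(z_l^\pm)_o$.
Replacing each $Z_{ij}$ by $E_i^-E_j^+$ therefore changes the sum by at most $\mu L^{-1/2}cC\eta$.
After this replacement the terms are orthogonal, and the square of the norm of the sum is
$$\sum_{i,j}r(i,j)^2\,\tau(E_i^-E_j^+)\,\|d_i\|_2^2\leq(\mu cC\eta)^2.$$
This proves the claim with $c_1:=2\mu cC$.

\textbf{Claim 2.}
The function $\omega$ can be chosen, independently of $k$, with $\sigma$ as small as we wish.

For $x\in X(y^\pm)$ and $N\geq1$ define a function $\omega^x$ as follows.
If $y^\pm$ fixes $x$, it is the indicator function of $x$.
Otherwise the orbit of $x$ under $y^\pm$ is infinite, and $\omega^x$ takes the value $\max(0,1-|j|/N)$ at $(y^\pm)^j(x)$ and vanishes elsewhere.
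The maximum $\omega$ of these finitely many functions is allowed in Construction \ref{con:derivation} and has $\sigma=O(N^{-1/2})$.

\textbf{Claim 3.}
For every $\varep>0$ there is an automorphism $\theta$ of $L(G)$ with $\|\theta(g)-g\|_2\leq\varep$ for all $g\in\Sigma$ and $\dist(\theta(s),L(G_0))\leq3\varep$.

We choose the parameters in the following order.
\begin{itemize}
\item Choose $\mu$ with $2/\mu+\mu^{-1/2}<\varep$, and then $h$. This fixes $D$ and $c_1$.
\item Choose $L$ so big that the last bound of Lemma \ref{lem:H} is below $\varep$ and that $6(c_1+C+1)DL^{-1/2}<\varep$. Then choose the $Z_{ij}$. This fixes $c_2$.
\item Choose $\omega$ with $c_2\sigma<\varep$.
\item Choose a large $k$. Since $\zeta\to0$ as $k\to\infty$, by \eqref{eq:eta} we may arrange that
$$(c_1+C+1)\eta\leq\varep\quad\text{and}\quad c_2(\sigma+C\zeta)\leq\varep.$$
\end{itemize}
Let $\theta$ be the automorphism attached to $\delta$ by Lemma \ref{lem:flow}.
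By Proposition \ref{prop:estimates}(1) it moves each $g\in\Sigma$ by at most $C\eta\leq\varep$.
Taking $K=H_o$ in Lemma \ref{lem:flow}, and using Claim 1 and Proposition \ref{prop:estimates}(2), we obtain
$$\|\theta(s)-e^{\ii H_o}se^{-\ii H_o}\|_2\leq\|\delta'(H_o)\|_2+\|\delta'(s)\|_2\leq2\varep.$$
Together with Lemma \ref{lem:H} this proves the claim.

The theorem follows from Claim 3, Lemma \ref{lem:generation} and Lemma \ref{lem:limit}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:B}]
An admissible set is obtained from $\Z[1/n]$, which consists of $q$ orbits, by adding at most countably many orbits one after the other.
Each element of $F_n[S]$ or $T[S]$ has finitely many breakpoints, so it appears at a finite stage.
Apply Theorem \ref{theo:one-orbit} at each stage and conclude by Lemma \ref{lem:limit}(2).
\end{proof}

\subsection{Identification of the Brown--Thompson groups}
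We first recall how groups of PL maps are described by diagrams.
Let $\Pi\subset\Q$ be a closed discrete subset of $\R$ with $\Z\subset\Pi$, $\Pi+q\Z=\Pi$ and $n\Pi\subset\Pi$.
A {\it cell} of level $l\geq0$ is an interval between two consecutive points of $n^{-l}\Pi$.
Its {\it type} is the class modulo $q\Z$ of its image under $x\mapsto n^lx$.
A cell of level $l$ is a union of cells of level $l+1$, and the word formed by their types depends only on its own type.
This gives one {\it rule} for each type.
We assume that each rule produces at least two cells.

Let $\mathcal G$ be the strict monoidal groupoid freely generated by the types, as objects, and the rules, as isomorphisms.
Its automorphism groups are the diagram groups of \cite{GS97}.

\begin{lemma}\label{lem:diagram}
Let $w$ be the word formed by the types of the cells of level $0$ in $[0,r]$, where $r\geq1$ is an integer.
The group of PL homeomorphisms of $[0,r]$ with breakpoints in $\bigcup_ln^{-l}\Pi$ is isomorphic to the automorphism group of $w$ in $\mathcal G$.
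\end{lemma}

\begin{proof}
The composites of rules starting at $w$ correspond to the partitions of $[0,r]$ into cells, and any two such partitions have a common refinement.
So, as with pairs of trees, an automorphism of $w$ is a pair of partitions with the same word of types, up to simultaneous refinement.
Matching the cells affinely defines a PL homeomorphism.
This is a group morphism, and it is injective because the identity map only comes from pairs of equal partitions.

Conversely, let $g$ be a PL homeomorphism as in the statement.
For big $l$ it is given on each cell of level $l$ by a formula $x\mapsto n^ex+d$ with $l\geq e$ and $n^{l-e}d\in q\Z$.
It then sends this cell onto a cell of level $l-e$ of the same type.
So the morphism is onto.
\end{proof}

\begin{proposition}\label{prop:Fn}
Let $p:=1/(n+1)$ and $S:=\Z[1/n]\cup\A\cdot p$. Then $F_n[S]$ is isomorphic to $F_{n+1}$.
\end{proposition}

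\begin{proof}
We have $n^2p=p+q$.
So $\Pi:=\Z\cup(\{p,np\}+q\Z)$ is as above, and $\bigcup_ln^{-l}\Pi=S$.
The types are
$$\mathsf a=[0,p],\quad\mathsf b=[p,np],\quad\mathsf c=[np,1],\quad\mathsf e_i=[i,i+1]\ \ (1\leq i<q).$$
Write $\mathsf e:=\mathsf e_1\cdots\mathsf e_{q-1}$, which is the empty word when $n=2$.
Multiplying each interval by $n$ gives the rules
$$\mathsf a\to\mathsf{ab},\qquad\mathsf b\to\mathsf{cea},\qquad\mathsf c\to\mathsf{bc},\qquad\mathsf e_i\to\mathsf e_i\cdots\mathsf e_{q-1}\,\mathsf{abc}\,\mathsf e_1\cdots\mathsf e_i.$$
By Lemma \ref{lem:diagram}, $F_n[S]$ is the automorphism group of $\mathsf{abc}$.

We change the free generators twice, as in \cite{GS06}.
The letter $\mathsf b$ does not occur on the right of its own rule.
Deleting this letter and this rule, and substituting $\mathsf{cea}$ for $\mathsf b$ elsewhere, therefore gives an equivalent monoidal groupoid.
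Its rules are
$$\mathsf a\to\mathsf{acea},\qquad\mathsf c\to\mathsf{ceac},\qquad\mathsf e_i\to\mathsf e_i\cdots\mathsf e_{q-1}\,\mathsf{acea}\,\mathsf c\,\mathsf e_1\cdots\mathsf e_i.$$
Next, compose the rule of each $\mathsf e_i$ with the inverse of the rule of $\mathsf a$, applied to the subword $\mathsf{acea}$.
This is an invertible change of generators, after which the rule reads
$$\mathsf e_i\to\mathsf e_i\cdots\mathsf e_{q-1}\,\mathsf{ac}\,\mathsf e_1\cdots\mathsf e_i.$$

Rename the $n$ letters $\mathsf a,\mathsf c,\mathsf e_1,\dots,\mathsf e_{q-1}$ as $\mathsf f_0,\dots,\mathsf f_{n-1}$, with indices modulo $n$.
All the rules now have the form $\mathsf f_i\to\mathsf f_i\mathsf f_{i+1}\cdots\mathsf f_{i+n}$.
These are the rules for the base $n+1$ and the set $\Pi=\Z$.
The word $\mathsf{abc}$ has become $\mathsf{aceac}$, which is isomorphic to $\mathsf{ac}=\mathsf f_0\mathsf f_1$.
By Lemma \ref{lem:diagram} again, its automorphism group is Brown's group $F_{n+1,2}$ of homeomorphisms of $[0,2]$ with slopes in $(n+1)^\Z$ and breakpoints in $\Z[1/(n+1)]$.
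Up to isomorphism $F_{n+1,r}$ does not depend on $r$ \cite[Section 4]{Brown}, so this group is $F_{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:A}]
Theorem \ref{theo:B} and Proposition \ref{prop:Fn} give $L(F_n)\cong L(F_{n+1})$ for all $n\geq2$.
\end{proof}

\subsection{The commutator subgroup}
The endpoints of the interval are fixed by $F$, so here inner automorphisms suffice.

\begin{proof}[Proof of Theorem \ref{theo:C}]
The group $[F,F]$ consists of the elements of $F$ that are the identity near $0$ and near $1$ \cite{CFP}.
In this proof $\kappa(x):=x/2$.
Choose $t\in F$ supported in $[0,1/2]$ and equal to $\kappa$ on $[0,1/4]$.
Let $\bar t$ be its mirror image under $x\mapsto1-x$.
Then $F$ is generated by $[F,F]$, $t$ and $\bar t$.

Take a non-trivial $y\in F$ supported in $[1/2,1]$ and integers $k,L\geq2$.
Apply Subsection \ref{sec:rokhlin} to the elements $z_i:=\kappa^{k+i}_*y$ of $[F,F]$, where $0\leq i\leq L$.
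They commute with $u:=\kappa^{k+L+1}_*t$, so
$$U:=\sum_{0\leq i<L}E_i\,u^{-i}$$
is a unitary.
It is supported in $[0,2^{-k}]$, hence $tUt^{-1}=\kappa_*U$.
By \eqref{eq:rokhlin},
$$P\,UtU^*=\sum_{0\leq i<L}PE_{i+1}\,u^{-i-1}(\kappa_*u)^i\,t.$$
Each element $u^{-i-1}(\kappa_*u)^it$ has slope $1$ at both endpoints.
So $UtU^*$ is within $\sqrt{2/L}$ of $L([F,F])$.

The mirror image $\bar U$ of $U$ does the same for $\bar t$, and $t,U$ commute with $\bar t,\bar U$.
Any given element of $[F,F]$ commutes with $U\bar U$ once $k$ is big enough.
Letting $k=L\to\infty$, the conjugations by $U\bar U$ satisfy the hypothesis of Lemma \ref{lem:limit}(1).
Hence $[F,F]\subset F$ is invisible.
\end{proof}

\end{document}
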